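\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\spec}{sp}

\title{Commensurability of free-by-cyclic groups is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
No algorithm decides whether two free-by-cyclic groups have isomorphic finite index subgroups. This remains true for hyperbolic free-by-cyclic groups, even when one group is fixed and the other is known to be quasi-isometric to it.
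\end{abstract}

\maketitle

\section{Introduction}

Two groups are \emph{commensurable} if some finite index subgroup of the first is isomorphic to some finite index subgroup of the second. A \emph{free-by-cyclic} group is the mapping torus $F\rtimes_\Phi\Z$ of an automorphism $\Phi$ of a finitely generated free group $F$. We prove that these groups have no effective classification up to commensurability.

\begin{theoremA}\label{thm:A}
There is an integer $\rho$ such that no algorithm decides, given two automorphisms of the free group of rank $\rho$, whether their mapping tori are commensurable.
\end{theoremA}

An automorphism $\Phi$ is \emph{atoroidal} if it has no non-trivial periodic conjugacy class. By Brinkmann \cite{Bri}, this happens exactly when its mapping torus is hyperbolic. At the other extreme, $\Phi$ is \emph{polynomially growing} if for each $g\in F$ the length of $\Phi^n(g)$ is bounded by a polynomial in $n$. We then call the mapping torus \emph{polynomial}. We prove Theorem~\ref{thm:A} for each of these two kinds of automorphisms, and the pairs of groups that we use are always quasi-isometric. If the rank may vary, then one of the two groups can be fixed.

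\begin{theoremA}\label{thm:B}
There are a hyperbolic free-by-cyclic group $G$ and a computable sequence of hyperbolic free-by-cyclic groups $G_n=F^{(n)}\rtimes_{\Phi_n}\Z$ such that:
\begin{enumerate}
\item $G$ and all the $G_n$ act freely and cocompactly on one simply connected $2$-complex;
\item the set of $n$ for which $G_n$ is commensurable to $G$ is not recursive.
\end{enumerate}
The same statement holds with ``polynomial'' in place of ``hyperbolic''.
\end{theoremA}

\begin{corollaryA}\label{cor:C}
The hyperbolic groups $G_n$ lie in one quasi-isometry class but in infinitely many commensurability classes. For those $n$ for which $G$ and $G_n$ are commensurable, the indices needed to reach isomorphic subgroups are not bounded by any computable function of $n$.
\end{corollaryA}

In contrast, the isomorphism problem is solvable for torsion-free hyperbolic groups \cite{Sel,DG}. Arzhantseva--Lafont--Minasyan \cite{ALM} constructed the first class of finite presentations with solvable isomorphism problem and unsolvable commensurability problem. Theorem~\ref{thm:B} shows that hyperbolic free-by-cyclic groups form such a class.

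Earlier work on free-by-cyclic groups and their relatives gives invariants, or classifies particular families. The growth type of $\Phi$ is a quasi-isometry invariant of the mapping torus; see \cite{Mut}. Casals-Ruiz--Kazachkov--Zakharov \cite{CKZ} determined the commensurability classes of right-angled Artin groups defined by trees of diameter four. These are polynomial free-by-cyclic groups, and they form infinitely many commensurability classes although they are all quasi-isometric \cite{BN}. Tao \cite{Tao} recently classified the tubular groups with one vertex and one edge.

\subsubsection*{Motivation from graph coverings}
Leighton's theorem \cite{Lei} says that two finite graphs with the same universal cover have a common finite cover. It fails for square complexes \cite{Wis}, but Woodhouse \cite{Woo} extended it to graphs with annuli attached along closed curves. Shepherd--Woodhouse \cite{SW} built on this to prove that quasi-isometry implies commensurability for one-ended hyperbolic groups whose non-cyclic JSJ vertex groups are rigid free groups. Taam--Touikan \cite{TT} proved the same for rigid surface groups.

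Our complexes are also obtained by attaching bands along closed curves. However, the vertex group to which they are attached contains fibred groups. The fibres carry information over unbounded distances, and this lets the search for a common finite cover simulate a computation.

\subsubsection*{Proof strategy}
We start with a group $R$ that fibres over $\Z$ in two ways, and form an HNN extension $M$ of $R$ over cyclic subgroups. The first fibration extends to $M$. The second does not, because the stable letters rescale it. A mismatch of this kind also underlies the non-separable surfaces of Rubinstein--Wang \cite{RW}.

To a system of linear equations modulo $2$ over $M$ we attach two free-by-cyclic groups. They are quasi-isometric if the system has a solution, and they are commensurable exactly when it has a periodic solution (Theorem~\ref{thm:groups}). The encoding is modelled on the graphs of Cai--F\"urer--Immerman \cite{CFI}. To extract a solution from a commensuration, we show that it induces an automorphism of a canonical tree. Canonical trees are used to turn commensurations into equations in, for instance, \cite{CKZ,GL}.

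It then remains to show that periodic solvability is undecidable (Proposition~\ref{prop:system}). A periodic function that is constant along the second fibre determines a finite set of roots of unity, and the stable letters raise these sets to powers. The order of a root of unity stores the two counters of a Minsky machine. For earlier undecidable problems about finite quotients, see \cite{Slo,BW}.

\section{Preliminaries on cyclic splittings}

This section sets up the gluing operations and the groups to which we apply them. All actions on trees are without inversions.

\subsection{Malnormal splittings and fibrations}
A family $(h_i)$ of infinite order elements of a group is \emph{malnormal} if $g\langle h_i\rangle g^{-1}\cap\langle h_j\rangle\ne1$ implies that $i=j$ and $g\in\langle h_i\rangle$.

\begin{definition}
A \emph{malnormal splitting} is a finite bipartite graph of torsion-free groups with infinite cyclic edge groups, whose two classes of vertices are as follows. A \emph{cyclic} vertex carries an infinite cyclic group. A \emph{large} vertex carries a non-cyclic group, in which generators of the incident edge groups form a malnormal family.
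\end{definition}

In the Bass--Serre tree of a malnormal splitting, no non-trivial element fixes two edges at a large vertex. So paths of length three have trivial pointwise stabilizers, and the action is acylindrical. A non-cyclic subgroup fixes at most one vertex, and such a vertex is large.

By the combination theorem \cite{BF}, an acylindrical finite graph of hyperbolic groups with quasiconvex edge groups has hyperbolic fundamental group. Hence a malnormal splitting with hyperbolic vertex groups defines a hyperbolic group.

A \emph{fibration} of $G$ is a non-zero homomorphism $\chi\colon G\to\Z$ whose kernel $F$ is finitely generated and free. Let $\chi(\tau)>0$, and let $\Phi$ be conjugation by $\tau$ on $F$. The fibration is \emph{polynomial} if $\Phi$ is polynomially growing. The identity
\[(w\tau)^n\tau^{-n}=w\,\Phi(w)\cdots\Phi^{n-1}(w)\qquad(w\in F)\]
shows that this does not depend on $\tau$. It also shows that, for a polynomial fibration, $\tau_1^n\tau_2^{-n}$ has polynomially bounded length in $F$ whenever $\chi(\tau_1)=\chi(\tau_2)>0$. Fibrations, and polynomial fibrations, restrict to finite index subgroups.

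\begin{lemma}\label{lem:fibre}
Let $G$ be the fundamental group of a finite graph of groups with infinite cyclic edge groups. Suppose that $\chi\colon G\to\Z$ is non-zero on each edge group $G_e$ and restricts to a fibration $\chi_v$ of each vertex group $G_v$. Then $\chi$ is a fibration, and it is polynomial if every $\chi_v$ is. If every $\chi_v$ is surjective, then
\[\rank(\ker\chi)-1=\sum_v\big(\rank(\ker\chi_v)-1\big)+\sum_e[\Z:\chi(G_e)].\]
\end{lemma}

\begin{proof}
The group $F=\ker\chi$ acts on the Bass--Serre tree with trivial edge stabilizers and finitely generated free vertex stabilizers. Above a vertex or edge $x$ of the graph of groups there are $[\chi(G):\chi(G_x)]<\infty$ orbits. So $F$ is free of finite rank, and the formula computes its Euler characteristic.

Suppose that every $\chi_v$ is polynomial. Take $j>0$ in the image of every edge group, and take $\tau\in\chi^{-1}(j)$ fixing a vertex $v$. Given $g\in F$, choose an element of $\chi^{-1}(j)$ in the stabilizer of each edge between $v$ and $gv$. This gives a chain $\tau=\tau_0,\dots,\tau_l=g\tau g^{-1}$ in which consecutive terms fix a common vertex. Each $\tau_i^n\tau_{i+1}^{-n}$ has polynomially bounded length, and hence so does their product $\tau^ng\tau^{-n}g^{-1}$.
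\end{proof}

\subsection{Blocks}

\begin{definition}
A \emph{block} is a group $R$ with an epimorphism $(\chi,\psi)\colon R\to\Z^2$ such that:
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} $\chi$ is a fibration, and $K=\ker\psi$ is finitely generated.
\item\label{B2} There is a computable malnormal family $(\eta_{p,j})_{p,j\ge0}$ in $R$ with $\chi(\eta_{p,j})=1$ and $\psi(\eta_{p,j})=p$.
\item\label{B3} If a finite index subgroup of $R$ acts acylindrically on a tree with trivial or cyclic edge stabilizers, then it fixes a vertex.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:blocks}
There is a hyperbolic block, and there is a block for which $\chi$ is polynomial.
\end{lemma}

\begin{proof}
In both cases we will have $H_1(R)=\Z^4$. For malnormality in \ref{B2}, it then suffices that the $\eta_{p,j}$ have distinct homology classes and that their non-trivial powers have cyclic centralizers. Indeed, suppose that $g\eta^ag^{-1}=\eta'^{\,a'}\neq1$ for members $\eta,\eta'$ of the family. Applying $\chi$ gives $a=a'$, and homology gives $\eta=\eta'$. So $g$ lies in the cyclic centralizer of $\eta^a$, which is generated by $\eta$ because $\chi(\eta)=1$.

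\emph{The hyperbolic block.} By Clay--Pettet \cite{CP}, every matrix in $\mathrm{GL}_3(\Z)$ is induced by a fully irreducible atoroidal automorphism of the free group of rank three. Apply this to the identity matrix. Let $R$ be the mapping torus and $\chi$ its natural fibration. Then $R$ is hyperbolic and $H_1(R)=\Z^4$.

Choose $\xi\colon R\to\Z$ with $(\chi,\xi)$ surjective. Having finitely generated kernel is an open condition on rays of integral characters \cite{BNS}. So $\psi=\xi+j\chi$ satisfies \ref{B1} for large $j$.

Choose $y_1,y_2,y_3\in R$ on which $(\chi,\psi)$ takes the values $(1,0)$, $(0,1)$, $(0,0)$, with $y_3$ non-zero in homology. Then $\eta_{p,j}=y_1y_2^py_3^j$ satisfies \ref{B2}, since non-trivial elements of a torsion-free hyperbolic group have cyclic centralizers.

By \cite[Corollary 15]{KK}, the mapping torus of a fully irreducible atoroidal automorphism has the Menger curve as its boundary. So the boundary of each finite index subgroup of $R$ is connected and has no local cut point. Such a group has no splitting over a trivial or cyclic subgroup \cite{Bow}. This gives \ref{B3}.

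\emph{The polynomial block.} Let
\[R=\langle y_1,y_2,y_3,y_4\mid[y_1,y_2],\,[y_2,y_3],\,[y_3,y_4]\rangle,\]
and let $\chi$ and $\psi$ take the values $(1,1,1,1)$ and $(1,1,2,2)$ on the generators. The group $R$ is an amalgam of three copies of $\Z^2$ over $\langle y_2\rangle$ and $\langle y_3\rangle$. So $\chi$ and $\psi$ are polynomial fibrations by Lemma~\ref{lem:fibre}.

Put $\eta_{p,j}=y_1^iy_2^{2-p-i}y_3^iy_4^{p-1-i}$ with $i=p+j+3$. All four exponents are non-zero, so every conjugate of a non-trivial power of $\eta_{p,j}$ involves all four generators. As the defining graph of $R$ is not a join, such a power has cyclic centralizer by the centralizer theorem of \cite{Ser}. This gives \ref{B2}.

For \ref{B3}, let a finite index subgroup $H$ act on a tree as stated. The splitting
\[R=\langle y_1,y_2,y_3\rangle*_{\langle y_2,y_3\rangle}\langle y_2,y_3,y_4\rangle\]
induces a splitting of $H$ over copies of $\Z^2$. Each of its vertex stabilizers $P$ has a non-trivial central element. This element is elliptic in the given tree, since otherwise $P$ would act faithfully on its axis. Its fixed set is bounded and $P$-invariant, so $P$ fixes a vertex, which is unique. Adjacent vertex stabilizers share a copy of $\Z^2$, so they fix the same vertex. Thus all the groups $P$ fix one vertex. Since $H$ permutes them by conjugation, it fixes that vertex too.
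\end{proof}

\subsection{The base group}\label{sec:base}
Fix a block $R$. Put $c=\eta_{0,0}$, $z=\eta_{1,0}$ and $C=\langle c\rangle\le K$. Fix a finite set $S_K$ which is minimal subject to $\langle C,S_K\rangle=K$.

Given $m\ge1$ and positive integers $p_1,\dots,p_m$, put $h_i=\eta_{p_i,2i}$ and $h_i'=\eta_{1,2i-1}$. Define
\[M=\langle R,t_1,\dots,t_m\mid t_ih_it_i^{-1}=h_i'\rangle,\qquad S=S_K\cup\{z,t_1,\dots,t_m\}.\]
We call $p_i$ the \emph{exponent} of $t_i$.

\begin{lemma}\label{lem:pairs}
The subgroup $C$ is malnormal in $M$. The map $(g,s)\mapsto\{gC,gsC\}$ is an injection from $M\times S$ to the set of two-element subsets of $M/C$.
\end{lemma}

\begin{proof}
By \ref{B2}, a non-trivial element of $C$ fixes only the vertex $R$ in the Bass--Serre tree of $M$. So $gCg^{-1}\cap C\ne1$ forces $g\in R$, and then $g\in C$.

No element of $S$ lies in $C$. Moreover $s'\notin Cs^{\pm1}C$ for distinct $s,s'\in S$. This follows from the minimality of $S_K$, the fact that $z\notin K$, and the exponent sums of the $t_i$. Hence $\{gC,gsC\}=\{g'C,g's'C\}$ implies $s=s'$. Then $g^{-1}g'$ preserves $\{C,sC\}$, so its square lies in $C\cap sCs^{-1}=1$. As $M$ is torsion-free, $g=g'$.
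\end{proof}

\section{Linear systems and canonical trees}\label{sec:trees}

Let $k$ be the field with two elements. We now translate linear algebra over $M$ into commensurability.

\begin{definition}\label{def:system}
Fix a non-zero finite $k$-vector space $A$ and subspaces $E_s\le A\times A$ for $s\in S$. A \emph{linear system} is a function $b$ that assigns a coset $b(g,s)$ of $E_s$ to each $(g,s)\in M\times S$, and satisfies $b(lg,s)=b(g,s)$ for all $l$ in some finite index subgroup $L\le M$. A \emph{solution} is a function $x\colon M/C\to A$ with
\[\big(x(gC),x(gsC)\big)\in b(g,s)\qquad\text{for all }(g,s)\in M\times S.\]
It is \emph{periodic} if it is invariant under left translation by a finite index subgroup of $M$. We write $0$ for the homogeneous system, in which $b(g,s)=E_s$.
\end{definition}

\begin{theorem}\label{thm:groups}
From the data above one can compute a finite presentation of a group $G(b,L)$ with the following properties.
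\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} $G(b,L)$ has a surjective fibration $\chi$ with kernel of rank
\[1+[M:L]\Big((|A|+1)\rank(\ker\chi|_R)+m-1+\sum_{s\in S}|E_s|\Big).\]
If $R$ is hyperbolic, then so is $G(b,L)$. If $\chi|_R$ is polynomial, then so is $\chi$.
\item\label{G2} If $b$ has a solution, then $G(b,L)$ acts freely and cocompactly on a simply connected $2$-complex that depends only on $M$, $A$ and $(E_s)$.
\item\label{G3} $G(b,L)$ is commensurable to $G(0,M)$ if and only if $b$ has a periodic solution.
\end{enumerate}
\end{theorem}

\subsection{The construction}
For each $a\in A$ take a copy $R_a$ of $R$, and write $y_a$ for the copy of $y\in R$. Let $W$ be the amalgam of $M$ and all the $R_a$ in which each $c_a$ is identified with $c$. There is a retraction
\[r\colon W\to M,\qquad r(y_a)=c^{\chi(y)-\psi(y)}.\]
Put $N=\ker r$ and $W_L=r^{-1}(L)$. Note that $z_a\in N$.

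Let $\Pi_b$ be the set of quadruples $\pi=(g,s,a,a')$ with $(a,a')\in b(g,s)$. The group $L$ acts freely on $\Pi_b$ through the first coordinate, with $[M:L]\sum_s|E_s|$ orbits. Put
\[w_\pi=g\,z_a\,s\,z_{a'}\,s^{-1}g^{-1}\in N,\qquad G(b,L)=\langle W_L,\ u_\pi\mid u_\pi^2=w_\pi\rangle,\]
where in the presentation $\pi$ runs over representatives of the $L$-orbits in $\Pi_b$.

We use two malnormal splittings of $W$. The first has a cyclic vertex $C$ joined to large vertices $M$ and $R_a$, $a\in A$. Call its Bass--Serre tree $T$.

The second has large vertices $R$ and $R_a$, all joined to a cyclic vertex $C$. For each $i$ it has one more cyclic vertex, joined to $R$ by two edges with groups $\langle h_i\rangle$ and $\langle h_i'\rangle$. Call its tree $\widehat T$. The cyclic vertices of $\widehat T$ have valence $|A|+1\ge3$ or $2$. Collapsing the edges at those of valence $2$ gives $T$, and the collapsed subtrees become exactly the vertices $wM$ with $w\in W$.

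Let $o$ be the vertex $M$ of $T$, and let $D$ be the ball of radius two about $o$. Its other vertices are the cosets $gC$ and $gR_a$ with $g\in M$. As $r(R_a)=C$, the rules
\[wM\mapsto o,\qquad wC\mapsto r(w)C,\qquad wR_a\mapsto r(w)R_a\]
define a simplicial retraction $\varphi\colon T\to D$, and $\varphi(wv)=r(w)\varphi(v)$ for $w\in W$.

For $\pi=(g,s,a,a')$, let $\sigma_\pi\subseteq D$ be the segment with vertices
\[gR_a,\quad gC,\quad o,\quad gsC,\quad gsR_{a'}.\]
By Lemma~\ref{lem:pairs}, the unoriented segment $\sigma_\pi$ determines $\pi$.

\begin{lemma}\label{lem:lines}
Each $w_\pi$ is hyperbolic in $T$. Call the $W_L$-translates of the axes of the elements $w_\pi$, $\pi\in\Pi_b$, the \emph{$b$-lines}.
\begin{enumerate}
\item The intersections of $D$ with the $b$-lines through $o$ are exactly the segments $\sigma_\pi$ with $\pi\in\Pi_b$.
\item As $\pi$ runs over representatives of the $L$-orbits, the $w_\pi$ form a malnormal family in $W_L$.
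\end{enumerate}
\end{lemma}

\begin{proof}
Write $w_\pi=\alpha\beta$, where $\alpha=gz_ag^{-1}$ and $\beta=(gs)z_{a'}(gs)^{-1}$. Since $z$ is not conjugate in $R$ into $C$, the fixed sets of $\alpha$ and $\beta$ are the two endpoints of $\sigma_\pi$. So $w_\pi$ is hyperbolic, and $\sigma_\pi\cup\alpha\sigma_\pi$ is a fundamental domain for its axis $\gamma_\pi$. Both $\alpha$ and $w_\pi$ lie in $N$. It follows that $\varphi(\gamma_\pi)=\sigma_\pi$, and that the vertices of $\gamma_\pi$ which $\varphi$ sends to $gR_a$ form a single $\langle w_\pi\rangle$-orbit.

(1) We have $\gamma_\pi\cap D=\sigma_\pi$. Conversely, suppose that $y\in W_L$ and that $y\gamma_\pi$ contains $o$. Then $y\gamma_\pi\cap D$ is a segment of length four which is fixed by $\varphi$. It is therefore equal to $\varphi(y\gamma_\pi)=\sigma_{r(y)\pi}$, and $r(y)\pi\in\Pi_b$.

(2) Let $\pi,\pi'$ be orbit representatives, and suppose that $y\in W_L$ conjugates a non-trivial power of $w_\pi$ to a power of $w_{\pi'}$. Then $y\gamma_\pi=\gamma_{\pi'}$. Applying $\varphi$ gives $r(y)\pi=\pi'$, so $\pi=\pi'$ and $y\in N$. After multiplying $y$ by a power of $w_\pi$, we may assume that it fixes $gR_a$. Then $y^2$ fixes $\gamma_\pi$ pointwise. By acylindricity and torsion-freeness, $y=1$.
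\end{proof}

Thus the presentation of $G(b,L)$ is a malnormal splitting, with one large vertex $W_L$ and cyclic vertices $\langle u_\pi\rangle$.

\subsection{Invariance of the tree}

\begin{proposition}\label{prop:canonical}
Suppose that $G=G(0,M)$ and $G'=G(b,L)$ are commensurable. Then there are finite index subgroups $J,J'\le W$, an isomorphism $\theta\colon J\to J'$ and a $\theta$-equivariant automorphism $\Theta$ of $T$ such that:
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} $\Theta$ maps the set of $0$-lines onto the set of $b$-lines;
\item\label{T2} $\Theta(o)=o$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\theta\colon H\to H'$ be an isomorphism between finite index subgroups of $G$ and $G'$. Let $Y$ and $Y'$ be the Bass--Serre trees of the defining splittings of $G$ and $G'$. The stabilizer of each large vertex of $Y$ or $Y'$ is a copy of $W$ or $W_L$, and so acts on a copy of $\widehat T$. By Lemma~\ref{lem:lines}, the non-trivial elements of the incident edge stabilizers are hyperbolic in that copy.

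\emph{Step 1: the large vertices of $Y$.} Let $p$ be such a vertex. For each large vertex $v$ of the corresponding copy of $\widehat T$, let $H_v$ be its stabilizer in $H_p$. This group is isomorphic to a finite index subgroup of $R$. By \ref{B3}, $\theta(H_v)$ fixes a vertex $q(v)$ of $Y'$, which is unique and large.

By \ref{B3} again, $\theta(H_v)$ is elliptic in the copy of $\widehat T$ at $q(v)$. Hence no non-trivial element of $\theta(H_v)$ fixes an edge of $Y'$ at $q(v)$, and so each such element has $q(v)$ as its only fixed point. If $v$ and $v'$ are at distance two, then $H_v\cap H_{v'}\ne1$, and therefore $q(v)=q(v')$. Thus $q(v)$ is independent of $v$. As $H_p$ permutes the groups $H_v$ by conjugation, $\theta(H_p)$ fixes this vertex.

The same argument applies to $\theta^{-1}$. Since non-cyclic subgroups fix at most one vertex, we obtain a $\theta$-equivariant bijection between the large vertices of $Y$ and those of $Y'$. After conjugating $H'$ in $G'$, we may assume that $\theta$ maps $J=H\cap W$ onto $J'=H'\cap W_L$.

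Call a non-trivial element of $J'$ \emph{marked} if it is conjugate in $W_L$ to a power of some $w_\pi$ with $\pi\in\Pi_b$. Define marked elements of $J$ in the same way, using $W$ and $\Pi_0$. An element is marked exactly when it fixes more than one large vertex of $Y'$, respectively $Y$. So $\theta$ is a bijection on marked elements.

\emph{Step 2: the tree $\widehat T$.} Both $J$ and $J'$ act on $\widehat T$. By \ref{B3}, the image under $\theta$ of the $J$-stabilizer of a large vertex $v$ fixes a unique large vertex $\Theta(v)$. Arguing likewise with $\theta^{-1}$, we see that $\Theta$ is a $\theta$-equivariant permutation of the large vertices.

Two distinct large vertices are at distance two exactly when their stabilizers in $J$, or equivalently in $J'$, meet non-trivially. The cyclic vertices correspond to the maximal sets of large vertices that are pairwise at distance two. So $\Theta$ extends to an automorphism of $\widehat T$. It preserves valence, so it descends to an automorphism of $T$ that permutes the vertices $wM$.

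The $0$-lines and the $b$-lines are the axes of the marked elements of $J$ and $J'$ respectively. This gives \ref{T1}. Finally, $N$ preserves the set of $b$-lines, and it acts transitively on the vertices $wM$ because $W=NM$. Composing $\Theta$ with an element of $N$, and $\theta$ with the corresponding conjugation, gives \ref{T2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
The Reidemeister--Schreier process gives a presentation of $W_L$, and hence one of $G(b,L)$.

\ref{G1}. Extend $\chi$ to $W$ by $\chi(t_i)=0$ and $\chi(y_a)=\chi(y)$. By Lemma~\ref{lem:fibre} applied to $\widehat T$, this is a fibration with kernel of rank $(|A|+1)\rank(\ker\chi|_R)+m$. Its restriction to $W_L$ is surjective, since $z_a\in W_L$. So the kernel of the restriction has index $[M:L]$ in $\ker\chi|_W$.

As $\chi(w_\pi)=2$, we may put $\chi(u_\pi)=1$ and apply Lemma~\ref{lem:fibre} again. Each $u_\pi$ adds one to the rank. Both splittings are malnormal, so each step preserves hyperbolicity. Each step also preserves polynomial growth.

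\ref{G2}. Fix a finite presentation of $M$ whose generators include $c$ and $S$, and one of $R$ whose generators include $c$ and $z$. Present $W$ by the first together with a copy of the second for each $a\in A$, all sharing the generator $c$. Let $X$ be the cover of the presentation complex corresponding to $N$. Its vertex set is $M$, and an edge labelled $y$ runs from $g$ to $g\,r(y)$.

Form $X_b$ by attaching, for each $\pi=(g,s,a,a')\in\Pi_b$, a loop $u_\pi$ at the vertex $g$ and a $2$-cell along the closed path $u_\pi^{-2}z_asz_{a'}s^{-1}$ based there. Then $L$ acts freely on $X_b$, and the quotient is a finite complex with fundamental group $G(b,L)$.

Let $x$ be a solution of $b$. We define an isomorphism $X_0\to X_b$. It fixes the vertices and all cells coming from the presentation of $M$. Every other cell of $X$ comes from the presentation of some $R_a$, and has all its vertices in a single coset $gC$. Send it to the corresponding cell for $R_{a+x(gC)}$. This defines an automorphism of $X$. Because $x$ is a solution,
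\[(g,s,a,a')\longmapsto\big(g,\ s,\ a+x(gC),\ a'+x(gsC)\big)\]
is a bijection $\Pi_0\to\Pi_b$, and the automorphism matches the corresponding attaching paths. So it extends to an isomorphism $X_0\to X_b$. Hence $G(b,L)$ acts freely and cocompactly on the universal cover of $X_0$.

\ref{G3}. If $x$ is invariant under a finite index subgroup $L'\le L$, then the isomorphism just constructed is $L'$-equivariant. So $L'\backslash X_0\cong L'\backslash X_b$, and the two groups are commensurable.

Conversely, suppose that they are commensurable, and take $\theta$ and $\Theta$ from Proposition~\ref{prop:canonical}. Then $\Theta$ preserves $D$. The set $Z=\{gR_0:g\in M\}$ contains exactly one neighbour of each vertex $gC$ of $D$, so the same is true of $\Theta(Z)$. Thus
\[\Theta(Z)=\{gR_{x(gC)}:g\in M\}\]
for a unique function $x\colon M/C\to A$. As $Z$ is $M$-invariant, $x$ is invariant under $\theta(J\cap M)=J'\cap M$, which has finite index in $M$.

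Fix $(g,s)\in M\times S$. Since $b(g,s)$ is non-empty, some $b$-line passes through $gC$ and $gsC$. By \ref{T1} and Lemma~\ref{lem:lines}(1), $\Theta^{-1}$ maps $\{gC,gsC\}$ to a pair $\{g'C,g's'C\}$ with $(g',s')\in M\times S$. Since $(0,0)\in E_{s'}$, some $0$-line passes through $g'R_0$ and $g's'R_0$. Its image is a $b$-line through $gR_{x(gC)}$ and $gsR_{x(gsC)}$. By Lemma~\ref{lem:lines}(1), and because $\sigma_\pi$ determines $\pi$, we get $(x(gC),x(gsC))\in b(g,s)$. So $x$ is a periodic solution.
\end{proof}

\section{Undecidability}

We first express the run of a machine by conditions on finite sets of roots of unity. We then express those conditions by a linear system.

\subsection{Counter machines and roots of unity}\label{sec:machines}
A \emph{two-counter machine} has finitely many states, including an initial state $q_0$, and two counters holding non-negative integers. We name the counters by the primes $\ell\in\{3,5\}$. Each state $q$ either halts or carries one instruction, of one of two kinds:
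\begin{itemize}
\item \emph{increment}: add one to counter $\ell$ and go to $q'$;
\item \emph{test}: if counter $\ell$ is zero go to $q'$, and otherwise subtract one from it and go to $q''$.
\end{itemize}
On input $n$, the machine starts at $q_0$ with $n$ in counter $3$ and $0$ in counter $5$. Let $\mathcal B$ be the set of inputs whose run visits only finitely many configurations.

By Minsky \cite[Chapter 14]{Min}, there is such a machine whose set of halting inputs is not recursive. For this machine $\mathcal B$ is not recursive either. Indeed, inputs outside $\mathcal B$ do not halt, and for an input in $\mathcal B$ we can follow the run until it halts or repeats.

The \emph{code} of a configuration with counter values $i,j$ is $3^{i+1}5^{j+1}$. For odd $d$, let $\Omega_d$ be the set of elements of order $d$ in $\bar k^\times$, where $\bar k$ is an algebraic closure of $k$. For $\Sigma\subseteq\bar k^\times$, write $\Sigma^p=\{\zeta^p:\zeta\in\Sigma\}$.

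Consider the following conditions on subsets of $\bar k^\times$. There is a set $\Sigma_q$ for each state, two more sets $\Sigma_{q,0}$ and $\Sigma_{q,+}$ for each test state, and two sets $Z_\ell$ and $P_\ell$ for each counter. Whenever $\{\ell,\ell'\}=\{3,5\}$, we require
\begin{equation}\label{eq:check}
Z_\ell^3\subseteq Z_\ell,\quad Z_\ell^5\subseteq Z_\ell,\quad Z_\ell\cap\Omega_{\ell^2}=\emptyset,\qquad P_\ell^{\ell'}\subseteq P_\ell,\quad P_\ell\cap\Omega_\ell=\emptyset.
\end{equation}
For each increment instruction we require
\begin{equation}\label{eq:inc}
\Sigma_q\subseteq\Sigma_{q'}^\ell.
\end{equation}
For each test instruction we require
\begin{equation}\label{eq:test}
\Sigma_q\subseteq\Sigma_{q,0}\cup\Sigma_{q,+},\quad
\Sigma_{q,0}\subseteq Z_\ell,\quad\Sigma_{q,0}\subseteq\Sigma_{q'},\quad
\Sigma_{q,+}\subseteq P_\ell,\quad\Sigma_{q,+}^\ell\subseteq\Sigma_{q''}.
\end{equation}
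So the outcome of a test is guessed, and the guess is checked on a side branch. This device comes from \cite{LMSS}.

\begin{lemma}\label{lem:sets}
\leavevmode
\begin{enumerate}
\item If finite sets satisfy \eqref{eq:check}--\eqref{eq:test} and $\Sigma_{q_0}$ contains an element of order $3^{n+1}5$, then $n\in\mathcal B$.
\item If $n\in\mathcal B$, then \eqref{eq:check}--\eqref{eq:test} can be satisfied by finite unions of sets $\Omega_d$, with $\Omega_{3^{n+1}5}\subseteq\Sigma_{q_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We show by induction along the run that whenever it reaches state $q$ with code $d$, the set $\Sigma_q$ contains an element $\zeta$ of order $d$. Since the sets are finite, this proves that $n\in\mathcal B$. Write $d=\ell^{i+1}\ell'^{\,j+1}$, where $\ell$ is the counter used at $q$.

At an increment, $\Sigma_{q'}$ contains an $\ell$-th root of $\zeta$. This root has order $\ell d$, because $\ell$ divides $d$.

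At a test with $i=0$, the element $\zeta^{\ell'^{\,j+1}}$ has order $\ell$. So $\zeta\notin P_\ell$ by \eqref{eq:check}, and hence $\zeta\in\Sigma_{q,0}\subseteq\Sigma_{q'}$.

At a test with $i\ge1$, the element $\zeta^{d/\ell^2}$ has order $\ell^2$. So $\zeta\notin Z_\ell$, and hence $\zeta\in\Sigma_{q,+}$. Then $\Sigma_{q''}$ contains $\zeta^\ell$, which has order $d/\ell$.

(2) Let $e$ be a power of $15$ divisible by all codes in the run. Let $\Sigma_q$ be the union of the $\Omega_d$ over the codes $d$ with which the run visits $q$. Let $P_\ell$ consist of the $e$-th roots of unity whose order is divisible by $\ell^2$, and let $Z_\ell$ consist of the other $e$-th roots of unity. Put $\Sigma_{q,0}=\Sigma_q\cap Z_\ell$ and $\Sigma_{q,+}=\Sigma_q\cap P_\ell$. Condition \eqref{eq:check} is immediate, and the others follow from $\Omega_{\ell d}^\ell=\Omega_d$.
\end{proof}

\subsection{The linear system of a machine}
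List the sets of Section~\ref{sec:machines} as $(\Sigma_\alpha)$. Allowing repeated terms, each condition has one of the two forms
\[\text{(a)}\quad\Sigma_{\alpha_0}^{e_0}\subseteq\Sigma_{\alpha_1}^{e_1}\cup\Sigma_{\alpha_2}^{e_2},\qquad\qquad\text{(b)}\quad\Sigma_\alpha\cap\Omega_j=\emptyset.\]
Fix an input $n$ and a factorization $3^{n+1}5=d\kappa$ in which $15$ divides $d$. Thus $\kappa$ is a power of $3$. The two main theorems will use different factorizations.

A group $M$ as in Section~\ref{sec:base} acts on functions $f\colon M\to k$ by $(yf)(g)=f(gy)$. All our unknowns are \emph{$K$-fixed} functions. In any $kR$-module, an element $y\in R$ preserves the space of $K$-fixed vectors and acts on it as $z^{\psi(y)}$.

Take an unknown $f_\alpha$ for each $\alpha$. To take a \emph{$p$-copy} of $f_\alpha$ means to introduce a new unknown $y$, a new stable letter $t$ of exponent $p$, and the equation
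\begin{equation}\label{eq:copy}
y=tf_\alpha.
\end{equation}
For each condition (a), take an $e_0$-copy $y_0$ of $f_{\alpha_0}$ and, for $i=1,2$, two $e_i$-copies $y_i,y_i'$ of $f_{\alpha_i}$. Impose
\begin{equation}\label{eq:a}
y_0=y_1+y_1'+y_2+y_2'.
\end{equation}
For each condition (b), take two $1$-copies $y,y'$ of $f_\alpha$. Let $\Gamma_j$ be the $j$-th cyclotomic polynomial modulo $2$, whose set of roots is $\Omega_j$, and impose
\begin{equation}\label{eq:b}
y=\Gamma_j(z)y'.
\end{equation}
Finally, take two $\kappa$-copies $y,y'$ of $f_{q_0}$ and impose
\begin{equation}\label{eq:input}
y+y'=\omega.
\end{equation}
The stable letters just introduced determine the group $M$. It remains to define the function $\omega$.

For odd $e$, let $U_e$ be the permutation module over $k$ on the set $(\Z/e)^2$, on which $R$ acts by translations through $(\chi,\psi)$. Let $t_i$ act by the shear $(u,v)\mapsto(u,v+(1-p_i)u)$. This shear takes $(1,p_i)$ to $(1,1)$, so $U_e$ becomes a $kM$-module.

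The sums over the $K$-orbits form a basis of the space $U_e^K$ of $K$-fixed vectors, and $z$ permutes them cyclically. So $U_e^K\cong k[z]/(z^e-1)$, which is a product of fields. If $\Sigma$ is a union of sets $\Omega_j$ with $j\mid e$, let $\epsilon_e(\Sigma)\in U_e^K$ be the idempotent that takes the value $1$ on $\Sigma$ and $0$ on the other $e$-th roots of unity.

Put $v_0=\epsilon_d(\Omega_d)\in U_d$. Choose a linear functional $\lambda$ on $U_d$ with $\lambda(v_0)=1$, and define
\[\omega(g)=\lambda(gv_0).\]
This function is non-zero, $K$-fixed and annihilated by $\Gamma_d(z)$. It is invariant under left translation by the kernel $L$ of the action of $M$ on $U_d$. Since $M$ acts by translations and shears, $[M:L]\le d^3$.

\begin{proposition}\label{prop:system}
The equations \eqref{eq:copy}--\eqref{eq:input} always have a solution in $K$-fixed functions. They have a periodic one if and only if $n\in\mathcal B$.
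\end{proposition}

\begin{proof}
\emph{A solution exists.} On a coset $gR$, a $K$-fixed function $f$ amounts to an arbitrary sequence $(f(gz^j))_{j\in\Z}$, and $z$ acts as the shift. Every non-zero polynomial in the shift is surjective on $k^\Z$.

The equations \eqref{eq:a}--\eqref{eq:input} concern each coset of $R$ separately. Each of them involves at least two unknowns, and no unknown occurs in two of them. So we can solve them on a coset even after one unknown has been prescribed there arbitrarily.

The equations \eqref{eq:copy} relate cosets that are adjacent in the Bass--Serre tree of $M$. Those relating one adjacent pair $gR$, $gt_iR$ are
\[y(gh_i'^{\,j})=f_\alpha(gt_ih_i^j),\qquad j\in\Z,\]
where $y$ is the copy attached to $t_i$. On each side, the arguments lie in pairwise distinct cosets of $K$, since $\psi(h_i)$ and $\psi(h_i')$ are non-zero. So once the unknowns have been chosen on one of the two cosets, these equations only prescribe some terms of a single unknown on the other. We can therefore build a solution by induction on the distance from the base vertex of the tree.

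\emph{A periodic solution implies $n\in\mathcal B$.} For a $K$-fixed vector $f$ with finite $\langle z\rangle$-orbit, let $\mu_f$ be the monic generator of its annihilator in $k[z]$. Let $\spec(f)\subseteq\bar k^\times$ be the finite set of roots of $\mu_f$. Clearly
\[\spec(f+f')\subseteq\spec(f)\cup\spec(f').\]
A periodic function factors through a finite quotient of $M$, so these notions apply to it.

Take a periodic solution, and put $\Sigma_\alpha=\spec(f_\alpha)$. Let $y=tf_\alpha$ be a $p$-copy, with $tht^{-1}=h'$. For each polynomial $Q$,
\[Q(z)y=Q(h')tf_\alpha=tQ(h)f_\alpha=tQ(z^p)f_\alpha.\]
So $\mu_y$ is the minimal polynomial of $z^p$ on $k[z]f_\alpha$. Hence $\spec(y)=\Sigma_\alpha^p$, and $\mu_y=\mu_{f_\alpha}$ if $p=1$.

Equation \eqref{eq:a} now gives condition (a). In \eqref{eq:b} we have
\[\mu_{f_\alpha}=\mu_y=\mu_{y'}/\gcd(\mu_{y'},\Gamma_j)=\mu_{f_\alpha}/\gcd(\mu_{f_\alpha},\Gamma_j).\]
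So $\mu_{f_\alpha}$ is coprime to $\Gamma_j$, which is condition (b).

Finally, $\spec(\omega)$ is a non-empty subset of $\Omega_d$, and it lies in $\Sigma_{q_0}^\kappa$ by \eqref{eq:input}. Since $3$ divides $d$ and $\kappa$ is a power of $3$, the set $\Sigma_{q_0}$ contains an element of order $d\kappa=3^{n+1}5$. By Lemma~\ref{lem:sets}(1), $n\in\mathcal B$.

\emph{If $n\in\mathcal B$, there is a periodic solution.} Take the sets $\Sigma_\alpha$ of Lemma~\ref{lem:sets}(2). Choose an odd multiple $e$ of $d$ such that they all consist of $e$-th roots of unity, and write $\epsilon=\epsilon_e$. Consider
\[V=U_d\oplus U_e\oplus U_e\]
as a $kR$-module only. We first solve \eqref{eq:a}--\eqref{eq:input} in $V^K$, with $(v_0,0,0)$ in place of $\omega$. Put $f_\alpha=(0,\epsilon(\Sigma_\alpha),0)$.

For \eqref{eq:a}, write $\Delta_i=\Sigma_{\alpha_i}^{e_i}$. Put $\Delta_1'=\Delta_0\cap\Delta_1$ and $\Delta_2'=\Delta_0\setminus\Delta_1$, so that $\Delta_i'\subseteq\Delta_i$. All of these are unions of sets $\Omega_j$. Set
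\[y_0=(0,\epsilon(\Delta_0),0),\qquad y_i=(0,0,\epsilon(\Delta_i)),\qquad y_i'=(0,\epsilon(\Delta_i'),\epsilon(\Delta_i)).\]
For \eqref{eq:b}, set $y'=f_\alpha$ and $y=\Gamma_j(z)f_\alpha$. For \eqref{eq:input}, set
\[y=(0,\epsilon(\Sigma_{q_0}^\kappa),0),\qquad y'=(v_0,\epsilon(\Sigma_{q_0}^\kappa),0).\]
In every case, a $p$-copy $y$ of $f_\alpha$ satisfies
\begin{equation}\label{eq:good}
\spec(y)=\Sigma_\alpha^p\qquad\text{and}\qquad k[z]y\cap U_d=0.
\end{equation}
For \eqref{eq:b} this uses $\Sigma_\alpha\cap\Omega_j=\emptyset$, and for \eqref{eq:input} it uses $\Omega_d\subseteq\Sigma_{q_0}^\kappa$.

We now define the action on $V$ of the stable letter $t$ attached to $y$, where $tht^{-1}=h'$. Let $V_h$ and $V_{h'}$ denote $V$ as a module over $k[\xi]/(\xi^e-1)$, with $\xi$ acting as $h$ and as $h'$ respectively. These modules are semisimple because $e$ is odd. They are isomorphic, by the shear on each summand.

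By \eqref{eq:good}, the vectors $f_\alpha\in V_h$ and $y\in V_{h'}$ have the same annihilator. It is generated by the square-free polynomial with set of roots $\Sigma_\alpha^p$. So there is an isomorphism of submodules
\[U_d\oplus k[h]f_\alpha\longrightarrow U_d\oplus k[h']y\]
which is the given action of $t$ on $U_d$ and takes $f_\alpha$ to $y$. By semisimplicity, these submodules have isomorphic complements. So the map extends to an isomorphism $V_h\to V_{h'}$, and we let $t$ act by this extension.

Each stable letter is attached to only one copy, so these choices do not interfere. They make $V$ a finite $kM$-module which contains $U_d$ as a submodule and in which \eqref{eq:copy} holds. Extend $\lambda$ to $V$. The map sending $v\in V$ to the function $g\mapsto\lambda(gv)$ is $M$-equivariant, has periodic values, and sends $(v_0,0,0)$ to $\omega$. It takes our vectors to a periodic solution.
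\end{proof}

These equations form a linear system in the sense of Definition~\ref{def:system}. To see this, add unknowns for $zy',z^2y',\dots$ in each equation \eqref{eq:b}, up to the degree of $\Gamma_j$, each defined as $z$ times the previous one. Let $A$ have one coordinate for each unknown, and let $x\colon M\to A$ be the tuple of all unknowns.

The function $x$ is $K$-fixed exactly when it factors through $M/C$ and satisfies $x(gs)=x(g)$ for all $s\in S_K$. Every other equation, evaluated at $g$, involves only $x(g)$ and $x(gs)$ for one $s\in\{z,t_1,\dots,t_m\}$. We assign the equations that involve only $x(g)$ to $s=z$. Let $b(g,s)\subseteq A\times A$ be the solution set of the equations assigned to $s$, and let $E_s$ be the solution space of their homogeneous parts.

By Proposition~\ref{prop:system}, each $b(g,s)$ is non-empty, so it is a coset of $E_s$. It depends on $g$ only through $\omega(g)$, so $b$ is $L$-invariant. Note that $m$, $A$ and the spaces $E_s$ depend only on the block and the machine, while $M$ depends in addition only on $\kappa$.

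\begin{example}
Consider the machine with one state, which increments counter $3$ forever. Condition \eqref{eq:inc} reads $\Sigma_{q_0}\subseteq\Sigma_{q_0}^3$. An element of order $15$ then forces elements of orders $45,135,\dots$, so there is no periodic solution. With the hyperbolic block, $G(0,M)$ and $G(b,L)$ are incommensurable hyperbolic free-by-cyclic groups that act freely and cocompactly on the same complex.
\end{example}

\subsection{Undecidability of commensurability}
Fix a machine for which $\mathcal B$ is not recursive, and let $R$ be either block from Lemma~\ref{lem:blocks}. By Theorem~\ref{thm:groups} and Proposition~\ref{prop:system}, the groups $G(0,M)$ and $G(b,L)$ act freely and cocompactly on the same simply connected $2$-complex, and
\begin{equation}\label{eq:final}
G(b,L)\text{ is commensurable to }G(0,M)\iff n\in\mathcal B.
\end{equation}
A presentation of $G(b,L)$ and the fibration $\chi$ are computable from $d$ and $\kappa$. So is a monodromy. Indeed, we can enumerate Tietze transformations until we reach the standard presentation of a mapping torus in which $\chi$ kills the free generators and sends the stable letter to $1$.

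\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take $\kappa=1$ and $d=3^{n+1}5$. Then $G=G(0,M)$ and the complex in \ref{G2} do not depend on $n$. Put $G_n=G(b,L)$ and apply \eqref{eq:final}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $d=15$ and $\kappa=3^n$, and consider the quasi-isometric groups $G(0,L)$ and $G(b,L)$. The first has finite index in $G(0,M)$. So by \eqref{eq:final} they are commensurable exactly when $n\in\mathcal B$.

By \ref{G1}, their fibres have the same rank. Since $[M:L]\le15^3$, this rank takes only finitely many values as $n$ varies. If commensurability were decidable in each of these ranks, then $\mathcal B$ would be recursive. The two choices of $R$ give the statement for atoroidal and for polynomially growing automorphisms.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The groups are quasi-isometric by Theorem~\ref{thm:B}(1). If two finitely presented groups are commensurable, then a search through finite index subgroups and Tietze transformations eventually confirms it. Suppose that the $G_n$ fell into finitely many commensurability classes. Running this search against one representative of each class would find the class of $G_n$, contrary to Theorem~\ref{thm:B}(2).

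A computable bound on the indices would reduce the commensurability of $G$ and $G_n$ to finitely many instances of the isomorphism problem for torsion-free hyperbolic groups. That problem is solvable \cite{Sel,DG}, so this again contradicts Theorem~\ref{thm:B}(2).
\end{proof}

\begin{thebibliography}{LMSS92}

\bibitem[ALM14]{ALM} G.~Arzhantseva, J.-F.~Lafont and A.~Minasyan, \emph{Isomorphism versus commensurability for a class of finitely presented groups}, J. Group Theory 17 (2014).

\bibitem[BN08]{BN} J.~Behrstock and W.~Neumann, \emph{Quasi-isometric classification of graph manifold groups}, Duke Math. J. 141 (2008).

\bibitem[BF92]{BF} M.~Bestvina and M.~Feighn, \emph{A combination theorem for negatively curved groups}, J. Differential Geom. 35 (1992); addendum and correction, 43 (1996).

\bibitem[BNS87]{BNS} R.~Bieri, W.~Neumann and R.~Strebel, \emph{A geometric invariant of discrete groups}, Invent. Math. 90 (1987).

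\bibitem[Bow98]{Bow} B.~Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups}, Acta Math. 180 (1998).

\bibitem[BW15]{BW} M.~Bridson and H.~Wilton, \emph{The triviality problem for profinite completions}, Invent. Math. 202 (2015).

\bibitem[Bri00]{Bri} P.~Brinkmann, \emph{Hyperbolic automorphisms of free groups}, Geom. Funct. Anal. 10 (2000).

\bibitem[CFI92]{CFI} J.-Y.~Cai, M.~F\"urer and N.~Immerman, \emph{An optimal lower bound on the number of variables for graph identification}, Combinatorica 12 (1992).

\bibitem[CKZ19]{CKZ} M.~Casals-Ruiz, I.~Kazachkov and A.~Zakharov, \emph{On commensurability of right-angled Artin groups I: RAAGs defined by trees of diameter 4}, Rev. Mat. Iberoam. 35 (2019).

\bibitem[CP12]{CP} M.~Clay and A.~Pettet, \emph{Current twisting and nonsingular matrices}, Comment. Math. Helv. 87 (2012).

\bibitem[DG08]{DG} F.~Dahmani and D.~Groves, \emph{The isomorphism problem for toral relatively hyperbolic groups}, Publ. Math. IH\'ES 107 (2008).

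\bibitem[GL26]{GL} R.~Gupta and N.~Lazarovich, \emph{Finite index rigidity of free-by-cyclic groups}, arXiv:2610.11383.

\bibitem[KK00]{KK} M.~Kapovich and B.~Kleiner, \emph{Hyperbolic groups with low-dimensional boundary}, Ann. Sci. \'Ecole Norm. Sup. 33 (2000).

\bibitem[Lei82]{Lei} F.~T.~Leighton, \emph{Finite common coverings of graphs}, J. Combin. Theory Ser. B 33 (1982).

\bibitem[LMSS92]{LMSS} P.~Lincoln, J.~Mitchell, A.~Scedrov and N.~Shankar, \emph{Decision problems for propositional linear logic}, Ann. Pure Appl. Logic 56 (1992).

\bibitem[Min67]{Min} M.~Minsky, \emph{Computation: Finite and Infinite Machines}, Prentice-Hall, 1967.

\bibitem[Mut24]{Mut} J.~P.~Mutanguha, \emph{On polynomial free-by-cyclic groups}, arXiv:2412.16150.

\bibitem[RW98]{RW} J.~H.~Rubinstein and S.~Wang, \emph{$\pi_1$-injective surfaces in graph manifolds}, Comment. Math. Helv. 73 (1998).

\bibitem[Sel95]{Sel} Z.~Sela, \emph{The isomorphism problem for hyperbolic groups I}, Ann. of Math. 141 (1995).

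\bibitem[Ser89]{Ser} H.~Servatius, \emph{Automorphisms of graph groups}, J. Algebra 126 (1989).

\bibitem[SW22]{SW} S.~Shepherd and D.~Woodhouse, \emph{Quasi-isometric rigidity for graphs of virtually free groups with two-ended edge groups}, J. Reine Angew. Math. 782 (2022).

\bibitem[Slo81]{Slo} A.~M.~Slobodskoi, \emph{Undecidability of the universal theory of finite groups}, Algebra i Logika 20 (1981).

\bibitem[TT19]{TT} A.~Taam and N.~Touikan, \emph{On the quasi-isometric rigidity of graphs of surface groups}, arXiv:1904.10482.

\bibitem[Tao26]{Tao} A.~Tao, \emph{Commensurability and quasi-isometry classification for one vertex one loop tubular groups}, arXiv:2609.05705.

\bibitem[Wis96]{Wis} D.~Wise, \emph{Non-positively curved squared complexes, aperiodic tilings, and non-residually finite groups}, Ph.D. thesis, Princeton University, 1996.

\bibitem[Woo21]{Woo} D.~Woodhouse, \emph{Revisiting Leighton's theorem with the Haar measure}, Math. Proc. Cambridge Philos. Soc. 170 (2021).

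\end{thebibliography}
\end{document}
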